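\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\bP}{\overline{\mathbb P}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\mathsf p}
\newcommand{\e}{\mathbf e}
\newcommand{\1}{\mathbf 1}

\title[Differentiability of the shape function]{Differentiability of the Shape Function of Directed Polymers and of First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z_N(0,x)$ denote the point-to-point partition function of the directed polymer on $\Z^d$, in an i.i.d.\ environment with exponential moments, and let $g(v)$ be the limit of $N^{-1}\log Z_N(0,x)$ as $x/N\to v$. We prove that $g$ is continuously differentiable in the interior of its domain, in every dimension and at every positive temperature. We also prove that the limit shape of first-passage percolation on $\Z^d$ has a $C^1$ boundary, for every $d\ge2$ and every atomless weight law with an exponential moment.
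\end{abstract}
\maketitle

\section{Main result}

Let $S$ be the simple random walk on $\Z^d$, $d\geq 1$, started at the origin, with law $\mathrm P_0$ and expectation $\mathrm E_0$. Let $\{\omega(n,x):n\ge1,\ x\in\Z^d\}$ be i.i.d.\ real random variables, with law $\Pbb$ and expectation $\E$. Fix $\beta\ge0$ such that
\[
\E e^{\beta|\omega(1,0)|}<\infty .
\]
Call $(n,x)$ \emph{reachable} if $\mathrm P_0(S_n=x)>0$, and set
\[
Z_n(0,x):=\mathrm E_0\Big[\exp\Big(\beta\sum_{i=1}^n\omega(i,S_i)\Big)\1_{\{S_n=x\}}\Big].
\]
Let $\U:=\{v\in\R^d:|v|_1\le1\}$, with interior $\U^\circ$. There is a continuous concave function $g:\U\to\R$, the \emph{shape function}, such that $N^{-1}\log Z_N(0,x_N)\to g(v)$ almost surely whenever $(N,x_N)$ is reachable and $x_N/N\to v$. This is classical, and it also follows from Section~\ref{sec:free}. The free energy with tilt $\theta\in\R^d$ is
\[
\Lambda(\theta):=\max_{v\in\U}\big(g(v)+\theta\cdot v\big)=\lim_{N\to\infty}\frac1N\log\sum_xe^{\theta\cdot x}Z_N(0,x).
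\]

\begin{theorem}\label{thm:polymer}
The function $g$ is continuously differentiable on $\U^\circ$, and $\Lambda$ is strictly convex on $\R^d$.
\end{theorem}

The second result concerns first-passage percolation. Let $d\ge2$ and attach i.i.d.\ weights $\tau_e\ge0$ to the edges of $\Z^d$. Let $T(x,y)$ be the least total weight of a path from $x$ to $y$. Under the assumptions below, $\mu(x):=\lim_n n^{-1}\E T(0,nx)$ extends to a norm on $\R^d$, whose unit ball is the \emph{limit shape} \cite{ADH}.

\begin{theorem}\label{thm:fpp}
Assume that the law of $\tau_e$ has no atoms and that $\E e^{\lambda\tau_e}<\infty$ for some $\lambda>0$. Then $\mu$ is continuously differentiable on $\R^d\setminus\{0\}$.
\end{theorem}

\subsection{Motivation and previous results}
How the logarithm of the partition function varies in space is a basic question about polymers. In dimension two there are precise answers when $\beta$ tends to zero with $N$. For the critical window, see the construction of the stochastic heat flow in \cite{CSZ} and the asymptotics of the maximum obtained by Cosco, Nakajima and Zeitouni \cite{CNZ}. The latter paper, which was the starting point of this work, compares nearby starting points by a swapping argument over dyadic time blocks together with moment bounds. At fixed $\beta$ in strong disorder, moments no longer describe the typical partition function, and even its leading order $g$ is poorly understood; see \cite{Comets} for background.

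Differentiability of the shape is a long-standing conjecture, both for polymers and for first-passage percolation \cite{ADH}. It is a standard hypothesis in the study of Busemann functions, infinite geodesics and Gibbs measures \cite{DH,JR}. It cannot follow from ergodicity alone, since any symmetric convex body is the limit shape of some stationary ergodic weights \cite{HM}.

Differentiability is known where $g$ can be computed, for instance where it equals its annealed counterpart, or in solvable planar models such as \cite{Sep}. Bakhtin and Dow \cite{BD1,BD2} proved it for models in continuous space whose environment can be sheared continuously. On the lattice, Auffinger and Damron \cite{AD} proved it at the edge of the percolation cone in the plane. The recent preprint \cite{OAI} proves it in all directions for planar first-passage percolation with Gamma weights. Theorem~\ref{thm:fpp} removes the restrictions to the plane and to that family of laws. We obtain no bound on the curvature, and we do not treat first-passage percolation with atoms.

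\subsection{Notation}\label{sec:notation}
Set
\[
\mathcal T_N:=\{4^k:k\in\mathbb N\}\cap[N^{1/8},N^{1/4}].
\]
A \emph{block} is a pair $B=(a,t)$ with $t\in\mathcal T_N$ and $a\in\{0,\dots,N-6t\}$. We associate with it
\[
b:=a+4t,\qquad I_B:=(a+t,a+2t]\cap\Z .
\]
Under $\bP$, with expectation $\bE$, we choose $t$, then $a$, then $s\in I_B$, each uniformly and independently of all other randomness. For large $N$, each of $s$ and $s+3t$ takes any given value with probability at most $2/N$. We write $\chi_K(y):=\max(-K,\min(y,K))$ for $y\in[-\infty,\infty]$.

\subsection{Structure of the paper}
If $g$ has a corner, then for some $w$ the costs of moving the endpoint by $kw$ and by $-kw$ add up to at least $ck$. We move the endpoint as follows. Choose $k$ well separated times, and translate the whole future environment by $w$ at each of them. This is a lattice substitute for the shears of \cite{BD1,BD2}, and it preserves the law of the environment. The path is then repaired in a block around each cut, which changes the free energy by an amount $\delta^w$ of order one. We must show that $\delta^w+\delta^{-w}$ has mean close to zero.

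The two translations are inverse to each other. It is therefore enough to show that the joint law of the environment in a block and of the points where the path enters and leaves it is almost invariant under the translation (Proposition~\ref{prop:invariance}). The danger is that a bounded local change may divert the path to a distant region.

Two averaging lemmas in Section~\ref{sec:prelim} exclude this. First, a position of the path has entropy $O(\log N)$, and there are order $\log N$ scales. At a typical scale, the logarithm of the density of the joint law above is then tight, after subtracting a term that the translation does not change. Second, a translation at a random time in the block is almost undetectable. Hence it cannot lower this logarithm on average, and invariance follows. Telescoping entropy over scales is a familiar device; see \cite{BDKY,Tao} for other uses.

Theorem~\ref{thm:polymer} is proved in Section~\ref{sec:polymer}, using a tail bound on $\delta^w$ from Section~\ref{sec:tails}. Theorem~\ref{thm:fpp} is proved in Section~\ref{sec:fpp}. There the same two lemmas show that an almost optimal path cannot stay away from the geodesic for long. Appendix~\ref{app} contains estimates on geodesics.

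\subsection{Conventions}
The constants $c,C>0$ may vary between occurrences. They may depend on the model and on parameters that have been fixed, but not on $N$. The symbol $o(1)$ refers to $N\to\infty$. We write $|\cdot|$ for the $\ell^1$ norm, $\e_1,\dots,\e_d$ for the coordinate vectors, and $H$ and $I$ for Shannon entropy and mutual information.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two averaging lemmas}\label{sec:averaging}
In this subsection, $(\omega_n)_{n\in\Z}$ are independent random elements of standard Borel spaces, called \emph{layers}, and $\Gamma_0,\dots,\Gamma_N$ are random variables with countably many values. We assume the following.
\begin{itemize}
\item[(M)] For every $s$, given $(\Gamma_s,\omega_{\le s})$, the sequence $\Gamma_{<s}$ is independent of $(\Gamma_{>s},\omega_{>s})$. Given $(\Gamma_s,\omega_{>s})$, the sequence $\Gamma_{>s}$ is independent of $(\Gamma_{<s},\omega_{\le s})$.
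\item[(H)] $\sum_{s=0}^NH(\Gamma_s)\le CN\log N$.
\end{itemize}
For a discrete variable $Y$, let $\p(Y\mid Y')$ be the conditional probability, given $Y'$, of the observed value of $Y$. For a block $B$, define
\begin{equation}\label{eq:Xi}
\begin{gathered}
\pi_B:=\p(\Gamma_a,\Gamma_b\mid\omega_{\le b}),\qquad \Xi_B:=\log(\pi_B/\phi_B),\\
\phi_B:=\p(\Gamma_a\mid\omega_{\le a+t})\;\p\big(\Gamma_b\mid\Gamma_{[a+2t,a+3t]},\omega_{(a+2t,b]}\big).
\end{gathered}
\end{equation}
Note that $\phi_B$ does not involve the layers with index in $I_B$.

\begin{lemma}\label{lem:entropy}
Under {\rm(M)} and {\rm(H)}, $\bE|\Xi_B|\le C$ for all large $N$.
\end{lemma}

\begin{proof}
Put $r:=a+2t$. By (M), $\p(\Gamma_b\mid\Gamma_a,\omega_{\le b})=\p(\Gamma_b\mid\Gamma_{\le a},\omega_{\le b})$. Hence $\Xi_B=\iota_1-\iota_2+\iota_3$, where
\begin{gather*}
\iota_1:=\log\frac{\p(\Gamma_a\mid\omega_{\le b})}{\p(\Gamma_a\mid\omega_{\le a+t})},\qquad
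\iota_2:=\log\frac{\p(\Gamma_b\mid\Gamma_{\le r+t},\omega_{\le b})}{\p(\Gamma_b\mid\Gamma_{\le a},\omega_{\le b})},\\
\iota_3:=\log\frac{\p(\Gamma_b\mid\Gamma_{\le r+t},\omega_{\le b})}{\p(\Gamma_b\mid\Gamma_{[r,r+t]},\omega_{(r,b]})}.
\end{gather*}
Each numerator is conditioned on more than its denominator. Thus $\E e^{-\iota_i}\le1$, which gives $\E|\iota_i|\le\E\iota_i+2$. We have
\begin{align*}
\E\iota_1&=H(\Gamma_a\mid\omega_{\le a+t})-H(\Gamma_a\mid\omega_{\le a+4t}),\\
\E\iota_2&=H(\Gamma_b\mid\Gamma_{\le b-4t},\omega_{\le b})-H(\Gamma_b\mid\Gamma_{\le b-t},\omega_{\le b}).
\end{align*}
With $a$ fixed, the sum of the first line over $t\in\mathcal T_N$ telescopes to at most $H(\Gamma_a)$. With $b$ fixed, the sum of the second is at most $H(\Gamma_b)$.

For $\iota_3$, let $X_n:=(\omega_n,\Gamma_n)$ and $h_r(i):=I(X_{(r,r+i]};X_{\le r}\mid\Gamma_r)$, which is nondecreasing in $i$. By the chain rule,
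\[
\E\iota_3=I\big(\Gamma_b;X_{\le r}\mid\Gamma_{[r,r+t]},\omega_{(r,b]}\big)\le h_r(2t)-h_r(t).
\]
By (M) and the independence of the layers,
\[
h_r(i)\le I(\omega_{>r};\omega_{\le r}\mid\Gamma_r)\le I(\omega_{>r};\Gamma_r\mid\omega_{\le r})\le H(\Gamma_r).
\]
With $r$ fixed, the sum of $\E\iota_3$ over $t$ is therefore at most $H(\Gamma_r)$. Altogether,
\[
\sum_B\big(\E|\Xi_B|-6\big)\le3\sum_sH(\Gamma_s)\le CN\log N .
\]
Each block has $\bP$-probability at most $C/(N\log N)$, and the bounds on $\E\iota_i$ concern nonnegative terms. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:average}
Let $\rho_1,\dots,\rho_N$ be random variables with values in $[0,M]$. For each block $B$, let $F_B$ be a random variable with values in $[0,1]$. Then, for large $N$,
\[
\big|\bE[(\rho_s-\rho_{s+3t})F_B]\big|\le CM(\log N)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Extend $\rho$ by zero, and put $A_t(a):=t^{-1}\sum_{s\in(a+t,a+2t]}(\rho_s-\rho_{s+3t})$. The map $\rho\mapsto A_t$ is a convolution whose Fourier multiplier at $\xi\in[-\pi,\pi]$ is bounded by $C\min(t|\xi|,(t|\xi|)^{-1})$. The squares of these bounds have a bounded sum over $t\in\mathcal T_N$. By Parseval's identity, $\sum_t\sum_aA_t(a)^2\le CM^2N$. Hence $\bE A_t(a)^2\le CM^2/\log N$. The expression to be estimated equals $|\bE[A_t(a)F_B]|$.
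\end{proof}

\subsection{Free energy bounds}\label{sec:free}
Let $f(n,x):=\E\log Z_n(0,x)$ for reachable $(n,x)$. This function is superadditive, and $|f(n,x)|\le Cn$.

We first recall the concentration bound
\begin{equation}\label{eq:conc}
\E\exp\big(\lambda(\log Z_n(0,x)-f(n,x))\big)\le e^{C\lambda^2n},\qquad|\lambda|\le1/2 .
\end{equation}
Let $V_i$ be the change in $\log Z_n(0,x)$ when the environment at time $i$ is set to zero. By Jensen's inequality, the conditional expectation of $e^{|V_i|}$ given the other layers is at most $C$. The increments $D_i$ of the martingale that reveals the layers in order therefore satisfy $\E[e^{|D_i|}\mid\text{past}]\le C$, and \eqref{eq:conc} follows from \cite[Theorem~2.1]{LW}.

Next, let $Z=\sum_xe^{h(x)}Z_n(0,x)>0$, where $h$ is deterministic and may take the value $-\infty$. Sample a path $\gamma$ from the corresponding polymer measure. Cut $[0,n]$ into $k$ intervals of lengths $n_i\le R$, where $R\ge2$, and let $y_i$ be the increments of $\gamma$ over them. Then
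\begin{equation}\label{eq:coarse}
\E\log Z\le\E\Big[h(\gamma_n)+\sum_{i=1}^kf(n_i,y_i)\Big]+Ck\sqrt{R\log R}.
\end{equation}
Indeed, $\log Z-h(\gamma_n)$ is a sum of $k$ point-to-point free energies, minus the logarithm of the polymer probability of $(y_1,\dots,y_k)$. There are at most $(2R+1)^{dk}$ such sequences, so the last term contributes at most $dk\log(2R+1)$ to the mean. By \eqref{eq:conc} with $\lambda=\frac12\sqrt{\log R/R}$, the maximum over all sequences of the centered sum has mean at most $Ck\sqrt{R\log R}$.

The proof of the next lemma uses the convex hull idea of Alexander \cite{Alexander}.

\begin{lemma}\label{lem:rate}
There is a continuous concave function $g$ on $\U$ such that, for all reachable $(n,x)$,
\[
0\le ng(x/n)-f(n,x)\le Cn^{0.7}.
\]
\end{lemma}

\begin{proof}
For $u\ge2$, let $g_u$ be the least concave function on $\U$ such that $ug_u(y/u)\ge f(u,y)$ for all reachable $(u,y)$. It is continuous. We claim that
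\begin{equation}\label{eq:gu}
ng_u(x/n)-Cu\le f(n,x)\le ng_u(x/n)+Cn\sqrt{\log u/u}.
\end{equation}
For the upper bound, use $uf(n,x)\le f(un,ux)$, then \eqref{eq:coarse} with $R=u$, and the concavity of $g_u$.

For the lower bound, Carath\'eodory's theorem gives a convex combination of at most $d+1$ terms with $x/n=\sum\alpha_iy_i/u$ and $ug_u(x/n)=\sum\alpha_if(u,y_i)$. Concatenate $\lfloor\alpha_in/u\rfloor$ copies of $(u,y_i)$ for each $i$. The remainder has the right parity and is a nonnegative combination of the $(u,y_i)$, so it is reachable. Its length is at most $(d+1)u$. Superadditivity now gives the lower bound.

Using \eqref{eq:gu} for two values $u,u'$ and letting $n\to\infty$, we get $g_{u'}\le g_u+C\sqrt{\log u/u}$. Thus $g_u$ converges uniformly to a function $g$, with $g\le g_u+C\sqrt{\log u/u}$. To conclude, take $u\to\infty$ and $u=\lceil n^{2/3}\rceil+1$ in \eqref{eq:gu}.
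\end{proof}

\begin{lemma}\label{lem:boundary}
For every $L$ there are $c>0$ and a compact set $\K\subset\U^\circ$ with the following property. If $A$ is affine, $|\nabla A|\le L$ and $A\ge g$ on $\U$, then $g\le A-c$ on $\U\setminus\K$.
\end{lemma}

\begin{proof}
By uniform continuity it suffices to prove the inequality on $\partial\U$. By symmetry, consider $v\in\partial\U$ with nonnegative coordinates. Let $x$ have nonnegative coordinates and $|x|=n$. Among the paths to $(n+l,x-l\e_1)$, keep those whose steps $-\e_1$ occur exactly at a prescribed set of $l$ times. By Jensen's inequality in these $l$ layers, the logarithm of their total weight has mean at least $f(n,x)-Cl$. Different sets of times give disjoint families of paths, so concavity of the logarithm yields
\[
f(n+l,x-l\e_1)\ge f(n,x)+\log\binom{n+l}{l}-Cl.
\]
Let $x/n\to v$ and $l/n\to\varepsilon$. With $v':=(v-\varepsilon\e_1)/(1+\varepsilon)$, this gives $(1+\varepsilon)g(v')\ge g(v)+\varepsilon\log(1/\varepsilon)-C\varepsilon$. Since $A(v)\ge g(v')-CL\varepsilon$, a small $\varepsilon=\varepsilon(L)$ gives $A(v)\ge g(v)+c$.
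\end{proof}

In particular, the maximum defining $\Lambda(\theta)$ is attained in $\U^\circ$, where $g$ is locally Lipschitz. Lemma~\ref{lem:rate} and \eqref{eq:coarse} with $k=1$ give, for fixed $\theta$,
\begin{equation}\label{eq:rate}
\Big|\E\log\sum_xe^{\theta\cdot x}Z_N(0,x)-N\Lambda(\theta)\Big|\le CN^{0.7}.
\end{equation}

\subsection{A counting bound}\label{sec:counting}
Let $D\ge2$ and $k\le Cl$. The number of sequences $y_1,\dots,y_k\in\Z^D$ with $\sum_i|y_i-y_{i-1}|\le l$, where $y_0=0$, is at most $2^{Dk}\binom{l+Dk}{Dk}\le(Cl/k)^{Dk}$. We use this in union bounds, together with the following elementary implication for a random integer $M\ge0$:
\begin{equation}\label{eq:count}
\Pbb(M\ge k)\le\big((Cl/k)^Dp\big)^k\ \text{ for all }k\ge1
\quad\Longrightarrow\quad(\E M^2)^{1/2}\le Clp^{1/D}.
\end{equation}

\section{Proof of Theorem \ref{thm:polymer}}\label{sec:polymer}

\subsection{Translating the future}
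Fix $\theta\in\R^d$. To have exact translation invariance, we work on the torus $\mathbb T:=(\Z/10N\Z)^d$ and start the path at a uniform point $\omega_0\in\mathbb T$. The other layers are $\omega_n:=(\omega(n,x))_{x\in\mathbb T}$, $1\le n\le N$. The weight of a nearest-neighbor path is the product over its steps of
\[
(2d)^{-1}\exp\big(\theta\cdot(\gamma_n-\gamma_{n-1})+\beta\omega(n,\gamma_n)\big).
\]
Let $Z^\theta(\omega)$ be the total weight of the $N$-step paths from $\omega_0$. Paths cannot wind around the torus, so their increments are well defined in $\Z^d$, and $Z^\theta$ has the law of the sum in \eqref{eq:rate}.

From now on $\Pbb$ is the joint law of $X=(\omega,\gamma)$, where $\gamma$ is sampled proportionally to its weight. Conditions (M) and (H) hold with $\Gamma_n=\gamma_n$. The law of $X$ is invariant under the finite group of translations of $\mathbb T$. We fix versions of the conditional probabilities in \eqref{eq:Xi} with the same invariance.

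Let $\mathfrak m$ be the product of the law of $\omega$ and the counting measure on $\mathbb T^{N+1}$. For $w\in\{\pm2\e_1,\dots,\pm2\e_d\}$, define $\sigma_s^wX$ by
\[
\omega(n,x)\mapsto\omega(n,x-w),\qquad\gamma_n\mapsto\gamma_n+w\qquad\text{for all }n>s,
\]
leaving the rest of $X$ unchanged. This map preserves $\mathfrak m$, and its inverse is $\sigma_s^{-w}$. Let $Z_{m,n}(X)$ be the total weight of the paths from $(m,\gamma_m)$ to $(n,\gamma_n)$. For $m\le s<n$, set
\[
\delta_s^w(m,n):=\log\frac{Z_{m,n}(\sigma_s^wX)}{Z_{m,n}(X)},\qquad\delta^w_{B,s}:=\delta^w_s(a,b),
\]
with $0/0:=1$. These variables may equal $-\infty$.

Theorem~\ref{thm:polymer} follows from two propositions. The first is proved in Section~\ref{sec:invariance} and the second in Section~\ref{sec:tails}.

\begin{proposition}\label{prop:invariance}
For each $w$, the ratio $\pi_B(\sigma_s^wX)/\pi_B(X)$ converges to $1$ in $\bP$-probability as $N\to\infty$.
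\end{proposition}

\begin{proposition}\label{prop:tails}
Let $j_N:=\lfloor N^{1/8}\rfloor$. There is $C_0\ge1$ such that, for each $w$, all large $N$ and $1\le j\le j_N$,
\[
\sum_{s=0}^{N-j}\Pbb\big(\delta_s^w(s,s+j)<-C_0j\big)\le C_0Nj^{-2}.
\]
For $j=j_N$, the sum is at most $N^{-10}$.
\end{proposition}

We will use Markov's inequality in the following form. If $Y$ takes values in $[-\infty,\infty)$ and $e^{Y'}\ge\E[e^Y\mid\mathcal A]$ for some $\sigma$-field $\mathcal A$, then
\begin{equation}\label{eq:markov}
\Pbb(Y>Y'+x)\le e^{-x},\qquad x\ge0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
Fix $\eta\ne0$, and choose $w$ with $\eta\cdot w>0$.

\emph{Step 1.} Let $s\in I_B$ and $j\le j_N$. Decompose $Z_{a,b}(\sigma^w_sX)$ according to the positions at times $s$ and $s+j$. This gives
\[
\exp(\delta^w_{B,s})\ge\E\big[\exp(\delta_s^w(s,s+j))\mid\omega,\gamma_a,\gamma_b\big].
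\]
By \eqref{eq:markov},
\[
\Pbb(\delta^w_{B,s}<-2C_0j)\le\Pbb\big(\delta_s^w(s,s+j)<-C_0j\big)+e^{-C_0j}.
\]
The same holds for $-w$. Let $\mathcal E$ be the event that $\delta^{\pm w}_{B,s}\ge-2C_0j_N$ for all $B$ and all $s\in I_B$. Proposition~\ref{prop:tails} gives $\Pbb(\mathcal E^c)\le N^{-8}$ and, for $K\ge1$,
\begin{equation}\label{eq:ui}
\bE\big[(-\delta^{\pm w}_{B,s}-K)_+;\mathcal E\big]\le C/K .
\end{equation}

The function $F:=\chi_K(\delta^{-w}_{B,s})$ depends only on $(\omega_{\le b},\gamma_a,\gamma_b)$. The law of this triple has density $\pi_B$ with respect to the law of $\omega_{\le b}$ times counting measure, and $\sigma_s^w$ preserves the latter measure. Therefore
\[
\big|\E F(\sigma_s^wX)-\E F(X)\big|\le2K\,\E\Big(1-\frac{\pi_B(\sigma^w_sX)}{\pi_B(X)}\Big)_+ .
\]
Moreover, $F(\sigma^w_sX)=-\chi_K(\delta^w_{B,s})$. By Proposition~\ref{prop:invariance}, $\bE[\chi_K(\delta^w_{B,s})+\chi_K(\delta^{-w}_{B,s})]\to0$. Combining this with \eqref{eq:ui} and letting $K\to\infty$, we obtain
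\begin{equation}\label{eq:balance}
\liminf_{N\to\infty}\bE\big[\delta^w_{B,s}+\delta^{-w}_{B,s};\mathcal E\big]\ge0 .
\end{equation}

\emph{Step 2.} Group the blocks according to $t$ and to the residue of $a$ modulo $4t$. By \eqref{eq:balance}, we can find one group $B_1,\dots,B_k$ and times $s_i\in I_{B_i}$ such that
\begin{equation}\label{eq:choice}
\sum_{i=1}^k\E\big[\delta^w_{B_i,s_i}+\delta^{-w}_{B_i,s_i};\mathcal E\big]\ge-o(k),\qquad k\ge N^{3/4}/5 .
\end{equation}
The time intervals of these blocks do not overlap. Let $\sigma^\pm$ be the composition of the maps $\sigma_{s_i}^{\pm w}$, and set
\begin{align*}
L^\pm&:=\log Z^{\theta\pm\eta}(\sigma^\pm\omega)-\log Z^\theta(\omega),\\
Y^\pm&:=\sum_{i=1}^k\delta^{\pm w}_{B_i,s_i}\pm\eta\cdot(\gamma_N-\gamma_0)+k\,\eta\cdot w .
\end{align*}
Decompose both partition functions according to the positions at the ends of the blocks and at time $N$. The map $\sigma^\pm$ acts injectively on these sequences of positions, and it adds $\pm kw$ to the total displacement. Hence $e^{L^\pm}\ge\E[e^{Y^\pm}\mid\omega]$.

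Since $\E(L^\pm)^2\le CN^2$ and $\Pbb(\mathcal E^c)\le N^{-8}$, inequality \eqref{eq:markov} gives
\[
\E L^\pm\ge\E[L^\pm;\mathcal E]-1\ge\E[Y^\pm;\mathcal E]-2 .
\]
Add the two bounds. The terms containing $\gamma_N-\gamma_0$ cancel. As $\sigma^\pm\omega$ has the law of $\omega$, \eqref{eq:rate} and \eqref{eq:choice} yield
\[
N\big(\Lambda(\theta+\eta)+\Lambda(\theta-\eta)-2\Lambda(\theta)\big)\ge2k\,\eta\cdot w-o(k)-CN^{0.7}.
\]
The right-hand side is positive for large $N$. Since $\theta$ and $\eta\neq0$ are arbitrary, $\Lambda$ is strictly convex.

\emph{Step 3.} Suppose that $g$ has two distinct supergradients $-\theta\pm\eta$ at $v\in\U^\circ$. Then $\Lambda(\theta')=g(v)+\theta'\cdot v$ for all $\theta'\in[\theta-\eta,\theta+\eta]$, contradicting Step 2. A concave function with a unique supergradient at each point of an open convex set is $C^1$ there.
\end{proof}

\subsection{Invariance of the block law: proof of Proposition~\ref{prop:invariance}}\label{sec:invariance}
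Write $\sigma_s=\sigma_s^w$. Fix $j\ge1$, and put $x:=C_0j$ and $M:=e^{3x}$. For $s\le N-j$, let $\nu_s(X)$ be the polymer probability, in the environment $\omega$, of the positions $(\gamma_n)_{n\notin(s,s+j)}$. Define
\[
\rho_s:=\min\Big(M,\frac{\nu_s(\sigma_s^{-1}X)}{\nu_s(X)}\Big),
\]
and set $\rho_s:=0$ for $s>N-j$. If $F\ge0$ does not depend on $(\gamma_n)_{n\in(s,s+j)}$, a change of variables gives
\begin{equation}\label{eq:change}
\E[\rho_sF(X)]\le\E F(\sigma_sX).
\end{equation}

\emph{Step 1.} We show that $\rho_s$ has mean close to one. The same change of variables gives $\E\rho_s\ge\Pbb(M\nu_s(\sigma_sX)\ge\nu_s(X))$. Also,
\[
\frac{\nu_s(\sigma_sX)}{\nu_s(X)}=\exp(\delta^w_s(s,s+j))\,\frac{Z^\theta(\omega)}{Z^\theta(\sigma_s\omega)} .
\]
The last fraction has the same law as
\[
\frac{Z^\theta(\sigma_s^{-1}\omega)}{Z^\theta(\omega)}\ge\E\big[\exp(\delta_s^{-w}(s,s+j))\mid\omega\big].
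\]
By \eqref{eq:markov}, we deduce that
\[
1-\E\rho_s\le\Pbb\big(\delta^w_s(s,s+j)<-x\big)+\Pbb\big(\delta^{-w}_s(s,s+j)<-x\big)+e^{-x}.
\]
Proposition~\ref{prop:tails} now gives
\begin{equation}\label{eq:mass}
\bE[1-\rho_{s+3t}]\le Cj^{-2}.
\end{equation}

\emph{Step 2.} Fix $K>2$ and let $F_B:=(K+\chi_K(\Xi_B))/(2K)$, with $F_B:=0$ where $\phi_B=0$. We may discard the values $s>a+2t-j$, which have probability $o(1)$. For the other values, \eqref{eq:change} applies to $F_B$.

Since $s+3t>b$, the function $F_B$ is invariant under $\sigma_{s+3t}$. Applying \eqref{eq:change} to $1-F_B$ at time $s+3t$ gives $\E[\rho_{s+3t}F_B]\ge\E F_B-\E[1-\rho_{s+3t}]$. By Lemma~\ref{lem:average} and \eqref{eq:mass},
\[
\bE F_B(\sigma_sX)\ge\bE[\rho_sF_B]-o(1)\ge\bE[\rho_{s+3t}F_B]-o(1)\ge\bE F_B-Cj^{-2}-o(1).
\]
As $j$ is arbitrary,
\begin{equation}\label{eq:nodrift}
\liminf_{N\to\infty}\bE\big[\chi_K(\Xi_B(\sigma_sX))-\chi_K(\Xi_B(X))\big]\ge0 .
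\end{equation}

\emph{Step 3.} Let $a+t<s<a+2t$. The map $\sigma_s$ fixes the arguments of the first factor of $\phi_B$, and translates all arguments of the second by $w$. So $\phi_B(\sigma_sX)=\phi_B(X)$, and
\[
\Xi_B(\sigma_sX)=\Xi_B(X)+\Delta,\qquad\Delta:=\log\frac{\pi_B(\sigma_sX)}{\pi_B(X)}\in[-\infty,\infty).
\]
For every real $y$,
\[
\chi_K(y+\Delta)-\chi_K(y)\le\max(\Delta,-2)+2\cdot\1_{\{|y|>K-2\}}.
\]
Use this in \eqref{eq:nodrift}, apply Lemma~\ref{lem:entropy}, and let $K\to\infty$. We get $\liminf_N\bE\max(\Delta,-2)\ge0$.

On the other hand $\bE e^\Delta\le1$, because $\pi_B\circ\sigma_s$ is a probability density. Consequently,
\[
\limsup_{N\to\infty}\bE\big[e^\Delta-1-\max(\Delta,-2)\big]\le0 .
\]
The integrand is nonnegative, and bounded away from zero when $\Delta$ is outside any given neighborhood of $0$. Hence $\Delta\to0$ in probability.\qed

\section{Proof of Proposition \ref{prop:tails}: the cost of a repair}\label{sec:tails}

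A repair on $[s,s+j]$ may be impossible if the path moves at maximal speed there. We show that this is rare. The \emph{velocity} on $[m,n]$ is $(\gamma_n-\gamma_m)/(n-m)$.

\subsection{Regular points}
Let $2\le R\le N$. Call $(s,y)$ \emph{$R$-regular} if the following holds for all $m<n$ in $[s-R,s+R]\cap[0,N]$, all $x$ within distance $3R$ of $y$, and all reachable $(n-m,z)$. The logarithm of the total weight of the paths from $(m,x)$ to $(n,x+z)$ is within $R^{3/4}$ of
\[
(n-m)\,g\Big(\frac z{n-m}\Big)+\theta\cdot z .
\]
By \eqref{eq:conc} and Lemma~\ref{lem:rate}, a given point fails to be $R$-regular with probability at most $p:=C\exp(-R^{1/3})$. These events are independent at times more than $2R$ apart.

Let $M$ be the largest number of irregular points, at times more than $2R$ apart, that a path from $\omega_0$ can visit. Section~\ref{sec:counting} applies to $M$, with $D=d+1$ and $l=2N$. Any such path visits at most $(2R+1)M$ irregular points. Hence
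\begin{equation}\label{eq:regular}
\sum_{s=0}^N\Pbb\big((s,\gamma_s)\text{ is not $R$-regular}\big)\le CN\exp(-R^{1/4}).
\end{equation}

\subsection{Velocities stay in the interior}
Let $W_R(s)$ be the interval of length $R$ with left endpoint $\min(s,N-R)$. It contains $s$ and increases with $R$. For a compact set $\K\subset\U^\circ$, put
\[
q(\K,R):=\sum_{s=0}^N\Pbb\big(\text{the velocity on }W_R(s)\text{ is not in }\K\big).
\]

\begin{lemma}\label{lem:velocity}
{\rm(i)} There is a compact $\K_0\subset\U^\circ$ such that $q(\K_0,R)\le CNR^{-0.3}$ for $2\le R\le N$, and $q(\K_0,N)\le C\exp(-N^{1/4})$.

{\rm(ii)} For every compact $\K\subset\U^\circ$ there is a compact $\K'\subset\U^\circ$ such that, for $2\le R\le R'\le\min(N,R^{5/4})$,
\[
q(\K',R)\le q(\K,R')+CN\exp(-R^{1/4}).
\]
\end{lemma}

\begin{proof}
(i) Take $\K_0$ from Lemma~\ref{lem:boundary}, applied to $A(v)=\Lambda(\theta)-\theta\cdot v$. Consider a family of nonoverlapping intervals of length $R$, and let $J$ be the number of them on which the velocity is not in $\K_0$. Complete the family to a partition of $[0,N]$ into at most $4N/R$ intervals of length at most $R$. By \eqref{eq:coarse}, Lemma~\ref{lem:rate} and \eqref{eq:rate},
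\[
N\Lambda(\theta)-CN^{0.7}\le N\Lambda(\theta)-cR\,\E J+CN\sqrt{\log R/R}.
\]
Thus $\E J\le CNR^{-1.3}$. The intervals $W_R(s)$, counted with multiplicity, split into at most $2R$ such families. This proves the first bound.

If $(0,\omega_0)$ is $N$-regular, the polymer probability that the velocity on $[0,N]$ is not in $\K_0$ is at most $CN^d\exp(2N^{3/4}-cN)$. This proves the second bound.

(ii) The supergradients of $g$ on $\K$ are bounded by some $L$. Take $\K'$ from Lemma~\ref{lem:boundary} for this $L$. Condition on $\omega$ and on the positions at the ends of $W_{R'}(s)$, and suppose that the velocity $v$ on this interval belongs to $\K$. Suppose also that the approximation in the definition of $R'$-regularity holds for all pairs of points that this bridge can visit. The last property is determined by the conditioning, and it holds whenever $(s,\gamma_s)$ is $R'$-regular.

Split the bridge into three parts at the ends of $W_R(s)$, and bound $g$ on each part by a supporting affine function at $v$. The conditional probability that the velocity on $W_R(s)$ is not in $\K'$ is then at most
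\[
C(R')^{2d}\exp\big(4(R')^{3/4}-cR\big)\le Ce^{-cR},
\]
because $(R')^{3/4}\le R^{15/16}$. Sum over $s$ and use \eqref{eq:regular}.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:tails}}
After increasing $C_0$, we may assume that $j$ is large. Set $R_0:=j$ and $R_{i+1}:=\min(N,\lfloor R_i^{5/4}\rfloor)$. Then $R_{10}\ge\min(N,j^9)$. Applying Lemma~\ref{lem:velocity}(ii) ten times, we find a compact $\K\subset\U^\circ$, independent of $j$ and $N$, such that
\[
q(\K,j)\le q(\K_0,R_{10})+CN\exp(-j^{1/4}).
\]
By Lemma~\ref{lem:velocity}(i), this is at most $CNj^{-2}$. If $j=j_N$, then $R_{10}=N$ and the bound is smaller than any power of $N$.

Suppose that the velocity on $[s,s+j]$ is in $\K$ and that $(s,\gamma_s)$ is $j$-regular. Then $(j,\gamma_{s+j}-\gamma_s+w)$ is reachable. The quantity $Z_{s,s+j}(\sigma_s^wX)$ is the total weight, in the environment $\omega$, of the paths from $(s,\gamma_s-w)$ to $(s+j,\gamma_{s+j})$. Since $g$ is bounded, regularity gives $\delta_s^w(s,s+j)\ge-Cj$. Together with \eqref{eq:regular}, this proves the proposition.\qed

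\section{Proof of Theorem \ref{thm:fpp}}\label{sec:fpp}

Under the assumptions of the theorem, geodesics exist and are almost surely unique \cite{ADH}. We use the following results of Alexander \cite{Alexander} and Kesten \cite{Kesten}. For $y\in\Z^d$ with $|y|\ge2$, and $0\le u\le c|y|$,
\begin{gather}
\mu(y)\le\E T(0,y)\le\mu(y)+C|y|^{1/2}\log|y|,\label{eq:alexander}\\
\Pbb\big(|T(0,y)-\E T(0,y)|\ge u|y|^{1/2}\big)\le Ce^{-cu}.\label{eq:kesten}
\end{gather}

\subsection{Reduction to an extreme direction}
Since $\mu$ is convex, it suffices to prove differentiability. Suppose that it fails. Then there are distinct linear forms $\ell_1,\ell_2\le\mu$ for which the face $\{\mu=\ell_1=\ell_2=1\}$ of the unit ball is nonempty. Let $v$ be an extreme point of this face. It is also an extreme point of the unit ball.

By symmetry we may assume that $v_1>0$. Since $\ell_1-\ell_2$ is nonzero and vanishes at $v$, there is $w\in\{\pm\e_2,\dots,\pm\e_d\}$ such that $\eta:=(\ell_1-\ell_2)(w)>0$. Call $x\in\Z^d$ \emph{admissible} if $x_1=N$ and $|x-Nv/v_1|\le3\sqrt N$. For admissible $x$ and $k\ge0$,
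\begin{equation}\label{eq:corner}
\mu(x+kw)+\mu(x-kw)\ge\ell_1(x+kw)+\ell_2(x-kw)\ge2\mu(x)+k\eta-C\sqrt N .
\end{equation}
The first differences of $y\mapsto\E T(0,y)$ are bounded. By averaging the second differences along a segment of length $\sqrt N$, we find $x$ such that $x$ and $x\pm w$ are admissible and
\begin{equation}\label{eq:second}
\E T(0,x+w)+\E T(0,x-w)-2\E T(0,x)\le CN^{-1/2}.
\end{equation}

Let $\gamma$ be the geodesic from $0$ to $x$, let $|\gamma|$ be its number of edges, and put $\mathbb H_s:=\{y:y_1=s\}$. The layer $\omega_s$ consists of the weights of the edges inside $\mathbb H_{s-1}$ and of the edges between $\mathbb H_{s-1}$ and $\mathbb H_s$. Let $\Gamma_s$ be the ordered list of the oriented edges of $\gamma$ between $\mathbb H_{s-1}$ and $\mathbb H_s$, and let $\mathcal N_s$ be its length. For $1\le s\le N$, let $e_s$ be its first entry. Finally, let $U_s$ be the sum, over the edges of $\Gamma_s$, of the weights of the adjacent edges inside $\mathbb H_s$.

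The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:geodesic}
The following hold uniformly over admissible endpoints $x$.
\begin{itemize}
\item[(a)] $\E|\gamma|^2\le CN^2$.
\item[(b)] For every Borel set $A$, the expected number of edges that touch $\gamma$ and have weight in $A$ is at most $CN\,\Pbb(\tau_e\in A)^{1/d}$.
\item[(c)] $\lim_{K\to\infty}\limsup_{N\to\infty}N^{-1}\sum_s\E[U_s;U_s>K]=0$.
\item[(d)] $\sum_{s}\Pbb(\gamma\text{ visits }\mathbb H_{s+h}\text{ and later }\mathbb H_s)=o(N)$, uniformly in $h\ge N^{1/9}$.
\end{itemize}
\end{lemma}

The pieces of $\gamma$ in $\{y_1\le s-1\}$ are geodesics of this half-space, with endpoints determined by $\Gamma_s$. Thus $\Gamma_{<s}$ is a function of $(\Gamma_s,\omega_{\le s})$. Likewise, $\Gamma_{>s}$ is a function of $(\Gamma_s,\omega_{>s})$. This gives (M). Moreover,
\[
H(\Gamma_s)\le H(|\gamma|)+H(\mathcal N_s)+C\,\E[\mathcal N_s\log|\gamma|].
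\]
Since $\sum_s\mathcal N_s\le|\gamma|$, Lemma~\ref{lem:geodesic}(a) gives (H).

\subsection{Almost optimal paths meet the geodesic}
Let $\mathcal H_B(K)$ be the event that some path from $0$ to $x$ has weight at most $T(0,x)+K$ and uses none of the edges $e_n$, $n\in I_B$.

\begin{proposition}\label{prop:ties}
For every $K>0$, $\bP(\mathcal H_B(K))\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Fix $r\ge1$ and write $X=(\omega,\Gamma)$. For $1\le s\le N-r$, define $X^s$ by replacing the weight of each of $e_s,\dots,e_{s+r-1}$ with the minimum of itself and an independent copy. This way of lowering weights is borrowed from \cite{BC}. The geodesic does not change. Let $G_s$ be the total decrease of the weights.

For a fixed path in place of $\gamma$, the modified environment has density at most $2^r$ with respect to the original one. If that path was the geodesic, then it still is. Summing over paths, we see that the law of $X^s$ has a density $\rho_s\le2^r$ with respect to the law of $X$.

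Let $F_B\in[0,1]$ be a function of $(\omega_{\le b},\Gamma_{\le b})$. Then $F_B(X^{s+3t})=F_B(X)$ for $s\in I_B$, and Lemma~\ref{lem:average} gives
\begin{equation}\label{eq:invisible}
\bE\big[F_B(X^s)-F_B(X)\big]=\bE\big[(\rho_s-\rho_{s+3t})F_B\big]\longrightarrow0 .
\end{equation}

We may discard the last $r$ values of $s\in I_B$, so that only layers in $I_B$ are modified. Given $(\omega_{\le b},\Gamma_b)$, let $\mathcal A(X)$ be the set of values of $\omega_{>b}$ for which the geodesic has the crossing list $\Gamma_b$. Then $\pi_B(X)$ is the probability of $\mathcal A(X)$. For every future in $\mathcal A(X)$, the lowered edges lie on the geodesic. Hence $\mathcal A(X)\subset\mathcal A(X^s)$ up to a null set. Since $\phi_B(X^s)=\phi_B(X)$,
\[
\Delta:=\Xi_B(X^s)-\Xi_B(X)=\log\frac{\pi_B(X^s)}{\pi_B(X)}\ge0 .
\]
By \eqref{eq:invisible}, $\bE[\chi_L(\Xi_B+\Delta)-\chi_L(\Xi_B)]\to0$ for every $L$. By Lemma~\ref{lem:entropy}, $\Xi_B$ is tight. It follows that $\Delta\to0$ in probability.

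Now take $F_B:=\Pbb(\mathcal H_B(K)\mid\omega_{\le b},\Gamma_b)$. This is the proportion of $\mathcal A(X)$ on which $\mathcal H_B(K)$ occurs. Suppose that $G_s>K$. For a future in $\mathcal A(X)$, the modification lowers the passage time by more than $K$, and does not affect the paths that avoid the edges $e_n$, $n\in I_B$. So $\mathcal H_B(K)$ fails after the modification, and $F_B(X^s)\le1-e^{-\Delta}$. A second application of \eqref{eq:invisible} gives
\[
\limsup_{N\to\infty}\bP(\mathcal H_B(K))\le\limsup_{N\to\infty}\bP(G_s\le K).
\]

Let $\tau_*$ be the minimum of the support of the weights, and let $\varepsilon>0$. By Lemma~\ref{lem:geodesic}(b) and the absence of atoms, there is $\delta>0$ such that the expected number of edges of $\gamma$ with weight at most $\tau_*+2\delta$ is at most $\varepsilon N$. With $\bP$-probability at least $1-4\varepsilon$, at least half of $e_s,\dots,e_{s+r-1}$ are heavier than this. Each such edge is lowered by at least $\delta$, independently, with probability at least $\Pbb(\tau_e\le\tau_*+\delta)>0$. Thus $\bP(G_s\le K)\le5\varepsilon$ for large $r$.
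\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:fpp}}
Let $\sigma_s\omega$ be obtained by translating the layers with index larger than $s$ by $w$. It has the law of $\omega$. Let $\gamma'$ be the geodesic from $0$ to $x+w$ in $\sigma_s\omega$, and let $U'_s$ be the analogue of $U_s$ for it. Let $\delta_s$ be its weight minus $T(0,x)$. Then
\begin{equation}\label{eq:meandelta}
\E\delta_s=\E T(0,x+w)-\E T(0,x).
\end{equation}

Translate the pieces of $\gamma$ in $\{y_1\ge s\}$ by $w$, and add one edge in $\mathbb H_s$ at each crossing. We call the resulting path in $\sigma_s\omega$ the \emph{crude repair} of $\gamma$. Its weight is at most $T(0,x)+U_s$. The reverse operation turns $\gamma'$ into a path $\widetilde\gamma$ from $0$ to $x$ in $\omega$, at an extra cost of at most $U'_s$. Hence
\begin{equation}\label{eq:crude}
-U'_s\le\delta_s\le U_s,
\end{equation}
and $\widetilde\gamma$ has weight at most $T(0,x)+U_s+U'_s$.

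\emph{Step 1.} For $t\in\mathcal T_N$, let $\mathcal L_{s,t}$ be the event that $\gamma'$ has the same oriented edges as $\gamma$ in $\{y_1\le s-3t\}$, and the same as $\gamma+w$ in $\{y_1\ge s+3t\}$. Choose $t\in\mathcal T_N$ and then $s\in[10t,N-10t]\cap\Z$ uniformly. We claim that $\mathcal L_{s,t}$ has probability $1-o(1)$.

By Lemma~\ref{lem:geodesic}(c), $U_s+U'_s$ is tight. Apply Proposition~\ref{prop:ties} to $\widetilde\gamma$ and to the blocks $(s-3t,t)$ and $(s,t)$. With probability $1-o(1)$, there is a vertex $z_-$ common to $\gamma$ and $\gamma'$ with first coordinate in $[s-2t,s-t]$. Likewise, there is a vertex $z_+$ common to $\gamma+w$ and $\gamma'$ with first coordinate in $[s+t,s+2t]$.

Apply Lemma~\ref{lem:geodesic}(d) to the twelve slabs of width $t/2$ that cover $\{|y_1-s|\le3t\}$. With probability $1-o(1)$, neither $\gamma$ nor $\gamma'$ moves backwards by $t$ within this region. In that case both stay in $\{y_1<s\}$ before $z_-$. The two environments agree there, so the paths coincide up to $z_-$ by uniqueness of geodesics. After $z_-$, both stay in $\{y_1>s-3t\}$. The same reasoning applies to $\gamma+w$ and $\gamma'$ on the two sides of $z_+$. This proves the claim.

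\emph{Step 2.} Let $\gamma^{s}$ be $\gamma'$ on $\mathcal L_{s,t}$, and the crude repair otherwise. By \eqref{eq:crude}, its weight is at most
\[
T(0,x)+\delta_s+V_{s,t},\qquad V_{s,t}:=(U_s+U'_s)\1_{\mathcal L_{s,t}^c}.
\]
By Step 1 and Lemma~\ref{lem:geodesic}(c), the average of $\E V_{s,t}$ over $(s,t)$ tends to zero. The same holds with $-w$ in place of $w$. Hence there are $t\in\mathcal T_N$ and an arithmetic progression $s_1,\dots,s_k$ with difference $7t$ and $k\ge N^{3/4}/8$, such that $\sum_i\E V_{s_i,t}=o(k)$ for both signs.

Consider the environment $\sigma_{s_1}\cdots\sigma_{s_k}\omega$, which again has the law of $\omega$. In the slab $\{|y_1-s_i|\le3t\}$, take the oriented edges of $\gamma^{s_i}+(i-1)w$. Outside these slabs, take those of $\gamma+iw$, where $i$ is the number of slabs to the left. These edges fit together into a unit flow from $0$ to $x+kw$, so they contain a path between these points. Their total weight is at most $T(0,x)+\sum_i(\delta_{s_i}+V_{s_i,t})$. By \eqref{eq:meandelta},
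\[
\mu(x\pm kw)\le\E T(0,x)+k\big(\E T(0,x\pm w)-\E T(0,x)\big)+o(k).
\]
Add the two bounds and use \eqref{eq:alexander} and \eqref{eq:second}. We obtain
\[
\mu(x+kw)+\mu(x-kw)\le2\mu(x)+o(k).
\]
For large $N$ this contradicts \eqref{eq:corner}.\qed

\appendix
\section{Estimates on geodesics: proof of Lemma \ref{lem:geodesic}}\label{app}

\emph{Parts (a) and (b).} Since there is no atom at $0$, a union bound gives $\delta_0>0$ with the following property. With probability at least $1-e^{-l}$, every self-avoiding path of $l$ edges from a given vertex has weight larger than $\delta_0l$. Bounding $T(0,x)$ by the weight of a fixed path, we get $\Pbb(|\gamma|\ge l)\le2e^{-cl}$ for $l\ge CN$. This proves (a).

Let $M_l$ be the largest number of edges with weight in $A$ touched by a path of at most $l$ edges from $0$. Section~\ref{sec:counting} gives $(\E M_l^2)^{1/2}\le Cl\,\Pbb(\tau_e\in A)^{1/d}$. Split according to the dyadic size of $|\gamma|/N$ and use the Cauchy--Schwarz inequality to obtain (b).

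\emph{Most pieces move forward.} Fix $\varepsilon>0$. Cut $\gamma$ into $m$ pieces of $j$ edges, followed by a shorter piece. Let $y_i$ and $T_i$ be their increments and weights. Call a full piece \emph{fast} if $T_i\le\max(\mu(y_i)-\varepsilon j,\delta_0j)$.

For large $j$, two given vertices are joined by a fast piece with probability at most $p:=Ce^{-c\varepsilon\sqrt j}$, by \eqref{eq:alexander}, \eqref{eq:kesten} and the choice of $\delta_0$. Different pieces use disjoint edges. By the van den Berg--Kesten inequality \cite{BK}, the probability that some self-avoiding path of $m$ pieces from $0$ has at least $\varepsilon m$ fast pieces is at most
\[
\big(2(2j+1)^dp^\varepsilon\big)^m\le e^{-m},
\]
once $j=j(\varepsilon)$ is large. So with probability $1-o(1)$, at most $\varepsilon m$ pieces of $\gamma$ are fast, $|\gamma|\le CN$, and $T(0,x)\le\mu(x)+\varepsilon N$.

On this event, $\sum_i(\mu(y_i)-T_i)_+\le C\varepsilon N$. Since $\sum_iT_i=T(0,x)$ and $\sum_i\mu(y_i)\ge\mu(x)$, it follows that
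\[
\sum_i|\mu(y_i)-T_i|\le C\varepsilon N,\qquad\sum_i\mu(y_i)\le\mu(x)+C\varepsilon N .
\]
Consider the probability measure on the unit ball with masses proportional to $\mu(y_i)$ at the points $y_i/\mu(y_i)$. Its barycenter is within $C\varepsilon$ of $v$. Since $v$ is extreme, the only probability measure on the ball with barycenter $v$ is the point mass at $v$. By compactness, $\sum_i|y_i-T_iv|\le\varepsilon'N$, where $\varepsilon'\to0$ as $\varepsilon\to0$.

Put $c_0:=\delta_0v_1/2$. Call a piece \emph{good} if it is full and $y_i\cdot\e_1\ge c_0j$, and \emph{bad} otherwise. A full bad piece that is not fast satisfies $|y_i-T_iv|\ge c_0j$. Let $\mathcal B$ be the total number of edges in bad pieces. Using (a) on the exceptional event, we conclude that for every $\varepsilon>0$ there is $j$ such that
\begin{equation}\label{eq:bad}
\limsup_{N\to\infty}N^{-1}\E\mathcal B\le\varepsilon .
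\end{equation}

\emph{Part (d).} If $\gamma$ passes from $\mathbb H_{s+h}$ to $\mathbb H_s$, then the bad pieces contained in the slab between these hyperplanes have at least $h-2j$ edges. A piece is contained in at most $h+1$ such slabs. For large $N$ there are therefore at most $2\mathcal B$ such values of $s$, and \eqref{eq:bad} gives (d).

\emph{Part (c).} Divide the first coordinate axis into intervals of length $c_0j/2$. Between two good pieces that start in the same interval, the polygonal line through the endpoints of the pieces must cross the next interval backwards. The total backward displacement of this line is at most $\mathcal B$. Hence at most $2\mathcal B/(c_0j)$ good pieces are not the first good piece to start in their interval.

The remaining good pieces contribute at most $Cj$ to each $\mathcal N_s$. Therefore $\sum_s(\mathcal N_s-Cj)_+\le C\mathcal B$. By \eqref{eq:bad}, the statement in (c) holds with $\mathcal N_s$ in place of $U_s$.

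Finally, $\sum_s(U_s-2dL\mathcal N_s)_+$ is at most twice the total weight of the edges that touch $\gamma$ and are heavier than $L$. By (b) and the exponential moment, its expectation is at most $CNe^{-cL}$. Since $L$ is arbitrary, (c) follows.\qed

\end{document}
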